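\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\usepackage[totalwidth=480pt, totalheight=680pt]{geometry}

\title{The Diagonal Dimension of Varieties in Characteristic Zero}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}

\newcommand{\Q}{\mathbf{Q}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\Ddim}{\mathrm{Ddim}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Perf}{\mathrm{Perf}}
\newcommand{\Kos}{\mathrm{Kos}}
\newcommand{\HH}{\mathrm{HH}}
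\newcommand{\rHC}{\widetilde{\mathrm{HC}}}
\newcommand{\rKi}{\widetilde{K}^{\mathrm{inf}}}
\newcommand{\step}[1]{\vspace{.5em}\noindent\underline{#1}}

\begin{document}

\maketitle

\begin{abstract}
We compute the diagonal dimension of a smooth projective $n$-fold $X$ in characteristic zero from an order of nilpotence $\nu$ of its Kodaira--Spencer class over $\Q$. It is $\max(n,2\nu)$ if $X$ is Fano, it is $\max(n+1,2\nu)$ if $X$ is not of Fano type, and it is always one of these two numbers. In particular, a diagonal dimension larger than $n+1$ is even.
\end{abstract}

\section{Introduction}

Throughout, $k$ is a field of characteristic zero and $X$ is a smooth, projective, geometrically connected variety of dimension $n\geq 1$ over $k$. Beilinson resolved the diagonal of $\mathbf{P}^n_k$ by $n+1$ box products. The \emph{diagonal dimension} of \cite{BF} measures how close one can come to this on $X$. It is the least integer $r=\Ddim(X)$ for which there are perfect complexes $G,H$ on $X$ with
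$$
\cO_\Delta\in\langle G\boxtimes H\rangle_{r+1}\subset D_{perf}(X\times_k X).
$$
This means that $\cO_\Delta$ can be made from $G\boxtimes H$ with sums, shifts, summands, and $r$ cones. The diagonal dimension bounds the Rouquier dimension \cite{Rou} from above, and it satisfies
\begin{equation}
\label{equation-classical}
n\leq \Ddim(X)\leq 2n,
\end{equation}
see \cite{EL}. Toric varieties attain the lower bound \cite{HHL}. Elagin and Lunts \cite{EL} expected that most varieties do not, and Olander \cite{Ola} confirmed this for curves: the diagonal dimension is $1$ in genus zero and $2$ otherwise. For a curve, (\ref{equation-classical}) allows only these two values. In this paper we find where in the interval (\ref{equation-classical}) the diagonal dimension lies when $n$ is arbitrary.

The answer depends on how far $X$ is from being defined over a number field. Put $W=\Omega_{k/\Q}$. The extension
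$$
0\to W\otimes_k\cO_X\to\Omega_{X/\Q}\to\Omega_{X/k}\to 0
$$
defines the \emph{Kodaira--Spencer class} $\kappa\in W\otimes_k H^1(X,T_X)$. Its value $\kappa(\delta)$ on a derivation $\delta$ of $k$ is the deformation obtained by applying $\delta$ to the coefficients of the equations of $X$. The extension also gives a Koszul resolution $\Kos^m$ of each $\Omega^m_{X/k}$, with terms $\Kos^m_j=\Sym^jW\otimes_k\Omega^{m-j}_{X/\Q}$. For $m=n$ it reads
$$
0\to\Sym^nW\otimes\cO_X\to\cdots\to W\otimes\Omega^{n-1}_{X/\Q}\to\Omega^n_{X/\Q}\to\omega_X\to 0.
$$
Write $\Kos^m_{\leq j}$ for the subcomplex with terms $\Kos^m_j,\dots,\Kos^m_0$, and define
\begin{align*}
\nu(X)&=\min\{j : \Kos^n_{\leq j}\to\omega_X\text{ has a section in } D(X)\},\\
\lambda(X)&=\max\{j : \kappa(\delta)^j\neq 0\text{ in }H^j(X,\wedge^jT_X)\text{ for some derivation }\delta\text{ of }k\}.
\end{align*}
For Calabi--Yau varieties, $\lambda$ is the length of the Griffiths--Yukawa coupling, as in \cite{VZ}. The integer $\nu$ is a derived version of it. We always have $0\leq\lambda\leq\nu\leq n$, and $\lambda=\nu$ when $\omega_X$ is ample or trivial (Proposition \ref{prop-nu}). Recall that $X$ is \emph{of Fano type} if there is an effective $\Q$-divisor $B$ with $(X,B)$ klt and $-(K_X+B)$ ample.

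\begin{thm}
\label{theorem-main}
For every $X$ we have
$$
\max(n,2\nu(X))\leq\Ddim(X)\leq\max(n+1,2\nu(X)).
$$
The first inequality is an equality if $X$ is Fano. The second is an equality if $X$ is not of Fano type.
\end{thm}

This determines $\Ddim(X)$ with one exception. If $X$ is of Fano type but not Fano, and $2\nu(X)\leq n$, we do not decide between $n$ and $n+1$. The exception does not affect the following corollary.

\begin{corollary}
\label{corollary-values}
The diagonal dimensions of smooth complex projective $n$-folds are exactly $n$, $n+1$, and the even integers between $n$ and $2n$. For $n\geq2$, we have $\Ddim(X)=2n$ if and only if $\kappa(\delta)^n\neq0$ for some $\delta$.
\end{corollary}

For instance, no threefold has diagonal dimension $5$. Here are some explicit cases of the formula. When $n=1$, the first is Olander's theorem over $\mathbf{C}$.

\begin{corollary}
\label{corollary-examples}
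Let $k=\mathbf{C}$.
\begin{enumerate}
\item If $X$ is a product of $n$ curves of positive genus, exactly $m$ of which cannot be defined over $\overline{\Q}$, then $\Ddim(X)=\max(n+1,2m)$.
\item If $\omega_X$ is ample or trivial, then $\Ddim(X)=\max(n+1,2\lambda(X))$. For an abelian variety, $\lambda(X)$ is the largest rank of a map $\kappa(\delta):H^0(X,\Omega_{X/k})\to H^1(X,\cO_X)$.
\item If $X\subset\mathbf{P}^{n+1}$ is a very general hypersurface of degree $d$, then
$$
\Ddim(X)=\begin{cases}\max\big(n,\,2\lfloor (n+2)(d-2)/d\rfloor\big)&\text{if }3\leq d\leq n+1,\\ 2n&\text{if }d\geq n+2.\end{cases}
$$
\end{enumerate}
\end{corollary}

The proof in \cite{Ola} uses the structure of complexes on a curve, and we take a different route. In Section \ref{section-reduction} we express $\Ddim(X)$ as the least length of a Hochschild cycle representing a certain class. We then compare Hochschild homology over $k$ and over $\Q$. Passing from one to the other introduces the polynomial algebra on $W$ with generators in degree $2$, which is where $2\nu$ comes from. This proves the lower bound. It also reduces the upper bound to Theorem \ref{theorem-connective}, which says that over $\Q$, and with suitable coefficients, discarding all positive Ext groups does not change Hochschild homology in nonnegative degrees. We prove this in Section \ref{section-rational-case} using algebraic $K$-theory. Section \ref{section-minimal} treats the case $\Ddim(X)=n$, and Section \ref{section-examples} proves the corollaries.

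Section \ref{section-rational-case} combines several ideas from the $K$-theory literature. Categories of acyclic complexes and their t-structures go back to Auslander, and were used to produce negative $K$-groups by Neeman \cite{Nee} and by Ramzi, Sosnilo and Winges \cite{RSW}. The vanishing of Nil groups that we need is a version of a theorem of Waldhausen; see \cite{BL,KK,LT2}. The use of cdh descent on the cone over $X$ follows Corti\~nas, Haesemeyer, Walker and Weibel \cite{CHWW}.

\section{Reduction to the Rational Numbers}
\label{section-reduction}

The aim of this section is Proposition \ref{prop-reduction}. We index complexes homologically, so $\tau_{\geq0}$ retains $H_i$ for $i\geq0$. Tensor products over dg algebras are derived. Let $\cC$ be a small dg category of bounded complexes of vector bundles on $X$, with \v{C}ech complexes as morphism complexes. It is a model of $D_{perf}(X)$. Put $L=\omega_X^{-1}$, and let $M_r$ be the dg endofunctor $-\otimes L[r-n]$ of $\cC$.

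Let $\cD$ be a dg category over $k$ with a dg endofunctor $M$, and let $k_0$ be $k$ or $\Q$. The Hochschild complex $\HH(\cD/k_0,M)$ is the total complex of the simplicial object
$$
C_p(\cD/k_0,M)=\bigoplus_{x_0,\dots,x_p}\cD(x_p,Mx_0)\otimes_{k_0}\cD(x_{p-1},x_p)\otimes_{k_0}\cdots\otimes_{k_0}\cD(x_0,x_1).
$$
A chain has \emph{length at most $r$} if its components in $C_p$ vanish for $p>r$. Its degree may differ from its length, since each $C_p$ is itself a complex.

\begin{lemma}
\label{lemma-translation}
The $k$-vector space $\HH_r(\cC/k,M_r)$ has dimension one. We have $\Ddim(X)\leq r$ if and only if it is spanned by the class of a cycle of length at most $r$.
\end{lemma}

\begin{proof}
Shifting $M$ shifts every $C_p$, so we may work with $\HH_n(\cC/k,M_n)$ instead. Box products compactly generate $D_{qc}(X\times X)$. Hence sending $N$ to $(x,y)\mapsto R\Hom(x\boxtimes y^\vee,N)$ identifies this category with the derived category of $\cC$-bimodules. Box products correspond to representable bimodules, and $\cO_\Delta$ to the diagonal bimodule. Tensoring over $\cC\otimes\cC^{op}$ with $\cC(-,M_n-)$ becomes the functor
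$$
N\mapsto R\Gamma(X,L\otimes \mathbf{L}\Delta^*N)=R\Hom(\cO_\Delta,N)[n],
$$
as one sees on box products. Thus $\HH_n(\cC/k,M_n)=\Hom(\cO_\Delta,\cO_\Delta)=k$.

Let $B_r\to\cO_\Delta$ correspond to the part of the bar resolution in simplicial degrees at most $r$, and put $B_{-1}=0$. The classes of cycles of length at most $r$ form the image of $\Hom(\cO_\Delta,B_r)\to\Hom(\cO_\Delta,\cO_\Delta)$. So we must show that $\Ddim(X)\leq r$ if and only if $B_r\to\cO_\Delta$ has a section.

Each $B_i/B_{i-1}$ is a direct sum of box products. If a section exists, then $\cO_\Delta$ is a summand of an iterated extension of $r+1$ such sums. Since $\cO_\Delta$ is compact, finite sums suffice \cite[Proposition 2.2.4]{BVdB}. Finitely many box products are summands of a single one, so $\Ddim(X)\leq r$.

For the converse, put $U_i=\mathrm{Cone}(B_i\to\cO_\Delta)$. The contracting homotopy of the bar resolution raises simplicial degree by one. Hence each of the $r+1$ maps $\cO_\Delta=U_{-1}\to U_0\to\cdots\to U_r$ induces zero on morphisms from box products. If $\Ddim(X)\leq r$, their composition vanishes by the ghost lemma \cite[Lemma 4.11]{Rou}. This gives a section.
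\end{proof}

Let $\Lambda$ be the Hochschild complex of $k$ over $\Q$ with the shuffle product. It is the realization of the simplicial ring $\Lambda_p=k^{\otimes_\Q(p+1)}$. Let $N_\bullet$ be a simplicial object in complexes which is a module over $\Lambda_\bullet$. Since geometric realization commutes with relative tensor products,
\begin{equation}
\label{equation-realization}
|N_\bullet|\otimes_\Lambda k\simeq|N_\bullet\otimes_{\Lambda_\bullet}k|.
\end{equation}
Now $\Lambda_p$ acts on $C_p(\cD/\Q,M)$ factor by factor. Every complex of $k$-vector spaces splits, so this complex of $\Lambda_p$-modules is a direct sum of shifts of $\Lambda_p$ and contractible complexes. In particular, (\ref{equation-realization}) gives
\begin{equation}
\label{equation-base-change}
\HH(\cD/\Q,M)\otimes_\Lambda k\simeq\HH(\cD/k,M),
\end{equation}
naturally in $(\cD,M)$.

We also need the Hochschild--Kostant--Rosenberg theorem. For an open affine $\mathrm{Spec}(A)\subset X$, the map
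$$
l\otimes a_1\otimes\cdots\otimes a_p\mapsto \tfrac{1}{p!}\,l\otimes da_1\wedge\cdots\wedge da_p
$$
is a quasi-isomorphism from the Hochschild complex of $A/\Q$ with coefficients in $L$ to $\bigoplus_p L\otimes\Omega^p_{A/\Q}[p]$, because $A$ is a filtered colimit of smooth $\Q$-algebras. It is natural in $A$ and takes shuffle products to wedge products. Morita invariance and Zariski descent \cite{Kel} therefore give compatible equivalences of algebras and modules
\begin{equation}
\label{equation-hkr}
\Lambda\simeq\bigoplus_p\wedge^pW[p],\qquad \HH(\cC/\Q,M_r)\simeq\bigoplus_pR\Gamma(X,L\otimes\Omega^p_{X/\Q})[p+r-n].
\end{equation}
The second formula also holds with $k$ in place of $\Q$.

\begin{prop}
\label{prop-reduction}
Fix $r\geq n$ and put $\sH=\HH(\cC/\Q,M_r)$.
\begin{enumerate}
\item If $\Ddim(X)\leq r$, then $2\nu(X)\leq r$.
\item Suppose $\cD\subset\cC$ is a $k$-linear dg subcategory, preserved by $M_r$, whose morphism complexes are zero in negative degrees. Suppose also that $\HH_i(\cD/\Q,M_r)\to H_i(\sH)$ is bijective for $i\geq0$. If $2\nu(X)\leq r$, then $\Ddim(X)\leq r$.
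\end{enumerate}
\end{prop}

\begin{proof}
By Lemma \ref{lemma-translation} and (\ref{equation-base-change}) we have a map
$$
\theta:H_r(\tau_{\geq0}\sH\otimes_\Lambda k)\to H_r(\sH\otimes_\Lambda k)=k.
$$

\step{Step 1.} $\theta$ is surjective if and only if $2\nu(X)\leq r$.

Let $P=\Lambda\otimes_k\Sym(W[2])$ be the Koszul resolution of $k$ over the exterior algebra $\Lambda$. Put $j=\lfloor r/2\rfloor$, and let $P_j=\Lambda\otimes_k\Sym^{\leq j}(W[2])\subset P$. The generators of $P_j$ have degree at most $2j\leq r$, and those of $P/P_j$ have degree at least $2j+2>r$. Therefore
$$
H_r(\tau_{<0}\sH\otimes_\Lambda P_j)=0=H_r(\tau_{\geq0}\sH\otimes_\Lambda P/P_j).
$$
It follows that $H_r(\tau_{\geq0}\sH\otimes_\Lambda P_j)$ surjects onto both $H_r(\sH\otimes_\Lambda P_j)$ and $H_r(\tau_{\geq0}\sH\otimes_\Lambda P)$. So $\theta$ has the same image as $H_r(\sH\otimes_\Lambda P_j)\to H_r(\sH\otimes_\Lambda P)$. By (\ref{equation-hkr}), the map $\sH\otimes_\Lambda P_j\to\sH\otimes_\Lambda P$ is
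$$
\bigoplus_mR\Gamma(X,L\otimes\Kos^m_{\leq j})[m+r-n]\to\bigoplus_mR\Gamma(X,L\otimes\Omega^m_{X/k})[m+r-n].
$$
Only $m=n$ contributes to $H_r$ of the target. On that summand we obtain $\Hom(\omega_X,\Kos^n_{\leq j})\to\Hom(\omega_X,\omega_X)$, which is surjective exactly when $\nu(X)\leq j$.

\step{Step 2.} If $\Ddim(X)\leq r$, then $\theta$ is surjective.

Put $N_p=\tau_{\geq0}C_p(\cC/\Q,M_r)$. The splitting noted before (\ref{equation-base-change}) shows that $N_p\otimes_{\Lambda_p}k\simeq\tau_{\geq0}C_p(\cC/k,M_r)$. Take a cycle of degree $r$ and length at most $r$ as in Lemma \ref{lemma-translation}. Its component in $C_p$ has internal degree $r-p\geq0$, and its component in $C_r$ is closed for the internal differential. So it is a cycle of $|\tau_{\geq0}C_\bullet(\cC/k,M_r)|$, which is $|N_\bullet|\otimes_\Lambda k$ by (\ref{equation-realization}). The $\Lambda$-module $|N_\bullet|$ is connective, so its map to $\sH$ factors through $\tau_{\geq0}\sH$. This proves the claim, and with it (1).

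\step{Step 3.} Proof of (2).

By (\ref{equation-base-change}) and the hypothesis, $\theta$ is the map $\HH_r(\cD/k,M_r)\to\HH_r(\cC/k,M_r)$. It is surjective by Step 1. A chain of degree $r$ for $\cD$ has length at most $r$, since $C_p(\cD/k,M_r)$ is zero in negative degrees. Now apply Lemma \ref{lemma-translation}.
\end{proof}

\section{Hochschild Homology over the Rational Numbers}
\label{section-rational-case}

For a full subcategory $\cE\subset\cC$, let $\cE^+$ be the dg subcategory with the same objects and with morphism complexes $\tau_{\geq0}\cC(x,y)$. This section is devoted to:

\begin{thm}
\label{theorem-connective}
Let $\mathcal{L}$ be a line bundle on $X$. Assume one of the following:
\begin{enumerate}
\item[(A)] $\cE=\cC$, and $M=-\otimes\mathcal{L}[s]$ with $s\geq1$;
\item[(B)] $\cE$ consists of the vector bundles, $M=-\otimes\mathcal{L}$, and $\mathcal{L}$ is ample.
\end{enumerate}
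Then $\HH_i(\cE^+/\Q,M)\to\HH_i(\cC/\Q,M)$ is bijective for all $i\geq0$.
\end{thm}

We first describe the difference between $\cE^+$ and $\cC$. A sequence of dg categories $\cD'\to\cD\to\cD''$ is \emph{exact} if $\Perf(\cD')\to\Perf(\cD)$ is fully faithful and the second functor identifies $\Perf(\cD'')$ with the idempotent completion of the quotient. The next lemma is essentially known, see \cite[Section 5]{RSW} for (A) and \cite{Nee} for (B).

\begin{lemma}
\label{lemma-acyclic}
In both cases there is an exact sequence $\cA\to\Perf(\cE^+)\to\Perf(\cC)$, where $\cA$ is a thick subcategory with a bounded t-structure on which $M$ induces a t-exact autoequivalence.
\end{lemma}

\begin{proof}
The category $D(\cE^+)$ of right dg modules has a standard t-structure, whose heart consists of the modules over $H_0(\cE)$. Write $h_E=\tau_{\geq0}\cC(-,E)$ for the module represented by $E\in\cE$. Let $E'\to E\to E''$ be a triangle with terms in $\cE$. By the long exact sequence of the triangle, the total cofiber of $h_{E'}\to h_E\to h_{E''}$ is the module
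$$
\mathrm{Coker}\big(\Hom(-,E)\to\Hom(-,E'')\big)
$$
placed in degree zero. Call such a module a \emph{defect}. Defects are perfect, and they map to zero in $D(\cC)$.

We claim that defects are closed under kernels, cokernels and extensions. In case (A) they are all the finitely presented modules, and the claim holds because a triangulated category has weak kernels. In case (B), call a module $F$ \emph{effaceable} if each element of each $F(E)$ is killed by pullback along some surjection of vector bundles onto $E$. The effaceable modules form a Serre subcategory. The module presented by a map $E\to E''$ is effaceable exactly when this map is surjective. So the defects are the finitely presented effaceable modules, which settles cokernels and extensions. Next, modules with a resolution by finitely generated projectives satisfy two-out-of-three in short exact sequences, and defects have such resolutions. Hence the image and then the kernel of a map of defects are finitely presented. This proves the claim.

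Let $\cA$ consist of the dg modules with bounded homology whose homology modules are defects. It has the required t-structure. The objects of $\cE$ generate $\cC$, so it remains to show that $\Perf(\cE^+)/\cA\to\Perf(\cC)$ is fully faithful on the $h_E$. By adjunction, the $\cE^+$-module $\cC(-,E)$ is right orthogonal to $\cA$. Thus it suffices to show that the cone $\tau_{<0}\cC(-,E)$ of $h_E\to\cC(-,E)$ lies in the localizing subcategory generated by $\cA$.

This cone is the colimit of its bounded truncations $\tau_{\geq-i}$. So it suffices to treat its homology modules $\Ext^i(-,E)$ for $i\geq1$. In case (A) they are defects. In case (B) they are effaceable by Serre vanishing. An effaceable module is a quotient of a direct sum of defects, with effaceable kernel. It therefore has a left resolution by direct sums of defects, which finishes the proof.
\end{proof}

For a dg category $\cD$ with an autoequivalence $M$, let $\cD[M]$ be the twisted polynomial category. It has the same objects as $\cD$, and
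$$
\cD[M](x,y)=\bigoplus_{w\geq0}\cD(x,M^wy).
$$
We call $w$ the \emph{weight}. If $\cR$ is any dg category with a nonnegative weight grading and $I$ is a localizing invariant, we write $\widetilde I(\cR)$ for the fiber of the split surjection $I(\cR)\to I(\cR_0)$. All $K$-theory is nonconnective, and all cyclic homology is over $\Q$.

\begin{lemma}
\label{lemma-exact}
If $\cD'\to\cD\to\cD''$ is an exact sequence with compatible autoequivalences $M$, then $\cD'[M]\to\cD[M]\to\cD''[M]$ is exact.
\end{lemma}

\begin{proof}
Only the morphisms in the quotient need to be computed. For $y\in\cD$, take the triangle $y'\to y\to y''$ in $D(\cD)$ with $y'$ in the localizing subcategory generated by $\cD'$ and $y''$ right orthogonal to $\cD'$. Induction to $\cD[M]$ followed by restriction is $\bigoplus_{w\geq0}M^w$, and this preserves the right orthogonal of $\cD'$. So the induced triangle is the corresponding triangle for $\cD'[M]\subset\cD[M]$. The morphisms from $x$ to $y$ in the quotient are therefore $\bigoplus_wR\Hom(x,M^wy'')=\bigoplus_w\cD''(x,M^wy)$.
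\end{proof}

The following is the form of Waldhausen's theorem that we need; compare \cite{BL} and \cite[Corollary C]{KK}.

\begin{lemma}
\label{lemma-nil}
$\widetilde K_i(\cA[M])=0$ for $i\geq0$.
\end{lemma}

\begin{proof}
In the stable category of pairs $(x,\varphi:x\to Mx)$ with $x\in\cA$, let $\mathrm{Nil}$ be the thick subcategory generated by the pairs $(x,0)$. The fundamental theorem for twisted polynomial extensions says that $\widetilde K(\cA[M])$ is the suspension of the cofiber of the split injection $K(\cA)\to K(\mathrm{Nil})$. See \cite[Theorem D]{LT2} for algebras and \cite[Theorem B]{KK} for categories. So we must show that $K_i(\cA)=K_i(\mathrm{Nil})$ for $i\geq-1$.

Since $M$ is t-exact, pairs can be truncated. A pair in the heart with $\varphi$ nilpotent is filtered by the kernels of the iterates of $\varphi$, and the graded pieces have $\varphi=0$. It follows that $\mathrm{Nil}$ consists of the pairs for which $\varphi$ is nilpotent on homology, and that it has a bounded t-structure. The same filtration shows that Quillen's d\'evissage applies to $\cA^\heartsuit\subset\mathrm{Nil}^\heartsuit$. A stable category with a bounded t-structure has the same $K_i$ as its heart for $i\geq0$ \cite{Bar}, and it has $K_{-1}=0$ \cite{AGH}. The lemma follows.
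\end{proof}

To pass to cyclic homology we use $K^{\mathrm{inf}}$, the fiber of the Chern character $K\otimes\Q\to\mathrm{HN}$ to negative cyclic homology. It is a localizing invariant, and we need three facts.
\begin{enumerate}
\item[(i)] A map of connective dg algebras which is surjective on $H_0$ with nilpotent kernel induces an equivalence on $K^{\mathrm{inf}}$ \cite{Goo2}, \cite[Theorem B]{LT1}.
\item[(ii)] On schemes, $K^{\mathrm{inf}}$ is insensitive to nilpotents and takes abstract blow-up squares to cartesian squares \cite[Theorem E]{LT1}.
\item[(iii)] For a nonnegatively graded $\cR$ we have $\widetilde{\mathrm{HN}}(\cR)\simeq\rHC(\cR)[1]$ \cite{Goo1}. Indeed, the Euler derivation acts invertibly on the positive weight part of the periodic complex, and its action is null-homotopic by the Cartan formula.
\end{enumerate}
By (iii), $\rKi$ commutes with filtered colimits of graded dg categories.

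\begin{lemma}
\label{lemma-inf}
In both cases, $\rKi(\cE^+[M])\to\rKi(\cC[M])$ is an equivalence.
\end{lemma}

\begin{proof}
The category $\cE^+[M]$ is the filtered union of its full subcategories on finite sets of objects containing $\cO_X$. Each of these is Morita equivalent to a connective dg algebra
$$
A=\bigoplus_{w\geq0}\tau_{\geq0}\cC(G,M^wG),
$$
where $G$ is the direct sum of its objects.

\step{Case (A).} We show that both sides vanish. The weight $w$ part of $H_0(A)$ is $\Ext^{sw}(G,G\otimes\mathcal{L}^w)$. This is zero for $w\gg0$, because $s\geq1$. By (i), $\rKi(A)=0$, so the left side vanishes.

Apply Lemma \ref{lemma-exact} to the localization sequences of Thomason and Trobaugh \cite{TT}. We find that $U\mapsto\rKi(\Perf(U)[M])$ has the Mayer--Vietoris property on the open subsets of $X$. For affine $U$, the category $\Perf(U)[M]$ is Morita equivalent to $\bigoplus_w\Gamma(U,\mathcal{L}^w)[sw]$. This algebra is connective with $H_0=\Gamma(U,\cO_X)$, so its $\rKi$ vanishes by (i). Hence the right side vanishes.

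\step{Case (B).} Let $R=\bigoplus_wH^0(X,\mathcal{L}^w)$, the endomorphism ring of $\cO_X$ in $\cE^+[M]$. We show that $\rKi(R)$ maps by an equivalence to both sides. Pullback gives a Morita equivalence from $\cC[M]$ to $\Perf(Y)$, where $Y=\mathrm{Spec}_X\bigoplus_{w\geq0}\mathcal{L}^w$. Since $\mathcal{L}$ is ample, $Y\to\mathrm{Spec}(R)$ is proper and is an isomorphism away from the vertex. The reduced fiber over the vertex is the zero section $X$. So $\rKi(R)\simeq\rKi(\cC[M])$ by (ii).

Let $e\in A$ be the projection onto $\cO_X$, so that $R=eAe$. The Drinfeld quotient \cite{Dri} gives an exact sequence $\Perf(R)\to\Perf(A)\to\Perf(A')$. Here $A'$ is a connective, weight graded dg algebra with $H_0(A')=A/AeA$, and its weight zero part is the corresponding quotient of $A_0$. Choose $a\geq0$ with $G\otimes\mathcal{L}^a$ globally generated. By Serre vanishing,
$$
H^0(X,G\otimes\mathcal{L}^a)\otimes\Hom(G,\mathcal{L}^b)\to\Hom(G,G\otimes\mathcal{L}^{a+b})
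$$
is surjective for $b\gg0$. Thus $A/AeA$ vanishes in large weights, and $\rKi(A')=0$ by (i). Hence $\rKi(R)\simeq\rKi(A)$, and we pass to the colimit.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem-connective}]
By Lemmas \ref{lemma-acyclic} and \ref{lemma-exact}, every localizing invariant $I$ gives a fiber sequence
$$
\widetilde I(\cA[M])\to\widetilde I(\cE^+[M])\to\widetilde I(\cC[M]).
$$
So $\rKi(\cA[M])=0$ by Lemma \ref{lemma-inf}. By (iii), this means $\widetilde K(\cA[M])\otimes\Q\simeq\rHC(\cA[M])[1]$. Lemma \ref{lemma-nil} now shows that $\rHC_i(\cA[M])=0$ for $i\geq-1$. Therefore
$$
\rHC_i(\cE^+[M])\to\rHC_i(\cC[M])
$$
is bijective for $i\geq0$. This map respects weights, and we take its weight one part. Over $\Q$, cyclic homology is computed by Hochschild chains modulo cyclic permutation. A tensor of weight one has exactly one factor of positive weight, and we can rotate it to the front. So the weight one part of $\rHC(\cD[M])$ is $\HH(\cD/\Q,M)$, and the theorem follows.
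\end{proof}

\section{The Minimal Case}
\label{section-minimal}

To complete Theorem \ref{theorem-main} we need an obstruction to the value $n$. We obtain it by restricting a short cycle to the generic point of $X$.

\begin{prop}
\label{prop-fano-type}
If $\Ddim(X)=n$, then $X$ is of Fano type.
\end{prop}

\begin{proof}
\step{Step 1.} A formula for the section $1\in H^0(X,L\otimes\omega_X)$.

By Lemma \ref{lemma-translation}, the class $1\in H^0(X,L\otimes\omega_X)=\HH_n(\cC/k,M_n)$ is represented by a cycle of length at most $n$. Let $G$ be the direct sum of $\cO_X$ and the objects occurring in this cycle. Put
$$
A=\Ext^*(G,G),\qquad N=\Ext^*(G,G\otimes L),\qquad F=k(X).
$$
Let $V$ be the generic fiber of the total homology sheaf of $G$. It is a graded $F$-vector space.

Consider the spectral sequence of the filtration by length. Its $E^2$ page is the Hochschild homology of the graded algebra $A$ with coefficients in $N$. The leading term of our cycle defines a class in $E^2_{n,0}$, which we represent by $\sum a_0\otimes\cdots\otimes a_n$ with $a_0\in N$ and $a_1,\dots,a_n\in A$ homogeneous. At the generic point, $A$ is replaced by $\End_F(V)$. By graded Morita invariance, the $E^2$ page there is concentrated in internal degree zero, where the supertrace identifies it with $L\otimes\Omega^\bullet_{F/k}$. Comparing the two spectral sequences gives
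\begin{equation}
\label{equation-trace}
1=\frac{1}{n!}\sum\ \sum_{i_0,\dots,i_n}\pm(a_0)_{i_0i_1}\,d(a_1)_{i_1i_2}\wedge\cdots\wedge d(a_n)_{i_ni_0}.
\end{equation}
The Morita isomorphism does not depend on a basis. So (\ref{equation-trace}) holds in $L\otimes\Omega^n_{F'/k}$ for every algebraic extension $F'/F$, with the matrix entries taken in any homogeneous basis of $V\otimes_FF'$.

Let $S\subset\bigoplus_{w\geq0}\End_F(V)\otimes L^w$ be the $k$-algebra generated by the images of $A$ and $N$. Let $R$ be the $k$-algebra generated by the ordinary traces of the elements of $S$. These elements act on the homology sheaf of $G$ modulo torsion, which is locally free in codimension one. Hence $R\subset\bigoplus_wH^0(X,L^w)$. For finitely many matrices in characteristic zero, the ring of traces of words is finitely generated, and the words span a finite module over it \cite[Theorem 3.4]{Pro}. Thus $R$ is finitely generated and $RS$ is a finite $R$-module.

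\step{Step 2.} The ratios of elements of $R$ of equal weight generate a field of transcendence degree $n$ over $k$. In particular, $L$ is big.

Suppose not, and let $F_0\subset\overline F$ be the algebraic closure of this field. Trivialize $L$ over $\overline F$ by a $w$th root of a nonzero element of $R$ of weight $w>0$, or arbitrarily if $R=k$. Then $R$ maps into $F_0$. Hence the $F_0$-algebra $S'\subset\End(V\otimes\overline F)$ generated by $A$ and $N$ is finite dimensional.

The homological grading is an action of $\mathbf{G}_m$ on $S'$. So the radical $J$ of $S'$ is homogeneous, and $S'/J$ is a product of endomorphism algebras of graded $F_0$-vector spaces. Filtering $V\otimes\overline F$ by the powers of $J$, we find a homogeneous basis in which $S'$ is block triangular and the diagonal blocks have entries in $F_0$. Only these blocks contribute to (\ref{equation-trace}). Since $\Omega^n_{F_0/k}=0$, the right side of (\ref{equation-trace}) vanishes, which is absurd.

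\step{Step 3.} Let $f_1,\dots,f_m$ be generators of $R$, of weights $w_i>0$. Let $v$ be a divisorial valuation of $F$, with log discrepancy $a(v)$ over $X$. Then $a(v)>\rho:=\min_iv(f_i)/w_i$.

Choose a generator $\eta$ of $\omega_X$ at the center of $v$, and trivialize $L$ by $\eta^{-1}$. Choose an integer $e>0$ with $e\rho\in\mathbf{Z}$. Let $\cO'$ be obtained from the valuation ring of $v$ by adjoining an $e$th root $\varpi$ of a uniformizer, and let $F'$ be its fraction field. An element of $R$ of weight $w$ has valuation at least $\rho w$, and $RS$ is finite over $R$. Therefore $A$ and $\varpi^{-e\rho}N$ generate a finite $\cO'$-subalgebra of $\End(V\otimes F')$. It preserves some graded lattice. Writing (\ref{equation-trace}) in a homogeneous basis of this lattice, we get
$$
\eta\in\varpi^{e\rho}\,\Omega^n_{\cO'/k}.
$$
But $\eta$ vanishes to order $e(a(v)-1)+e-1=e\,a(v)-1$ in $\Omega^n_{\cO'/k}$. So $a(v)>\rho$.

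\step{Step 4.} Conclusion.

Let $w\geq2$ be a common multiple of the $w_i$, and let $D$ be a general member of the linear system spanned by the $f_i^{w/w_i}$. By Step 3 and Bertini's theorem on a log resolution of this system, $(X,D/w)$ is klt. By Step 2, we can write $-K_X\sim_\Q D_1+D_2$ with $D_1$ ample and $D_2$ effective. Put $B=(1-\epsilon)D/w+\epsilon D_2$ for a small rational $\epsilon>0$. Then $(X,B)$ is klt and $-(K_X+B)\sim_\Q\epsilon D_1$ is ample.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem-main}]
The lower bound follows from (\ref{equation-classical}) and Proposition \ref{prop-reduction}(1). For the upper bound, let $r=\max(n+1,2\nu(X))$. Case (A) of Theorem \ref{theorem-connective} applies to $M_r$. So Proposition \ref{prop-reduction}(2), with $\cD=\cC^+$, gives $\Ddim(X)\leq r$.

The two bounds agree unless $2\nu(X)\leq n$, so assume this. If $X$ is Fano, case (B) of Theorem \ref{theorem-connective} applies to $M_n$, and Proposition \ref{prop-reduction}(2) gives $\Ddim(X)=n$. If $X$ is not of Fano type, Proposition \ref{prop-fano-type} gives $\Ddim(X)=n+1$.
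\end{proof}

\section{The Kodaira--Spencer Class}
\label{section-examples}

It remains to compute $\nu$ in the cases listed in the introduction.

\begin{prop}
\label{prop-nu}
\begin{enumerate}
\item We have $\lambda(X)\leq\nu(X)$.
\item If $j\geq\lambda(X)$ and $H^{j+1}(X,\wedge^pT_X)=0$ for all $p>j+1$, then $\nu(X)\leq j$. In particular, $\nu(X)=n$ if and only if $\lambda(X)=n$.
\item If $\omega_X$ is ample or trivial, then $\nu(X)=\lambda(X)$.
\end{enumerate}
\end{prop}

\begin{proof}
Put $Z_j=\mathrm{Coker}(\Kos^n_{j+1}\to\Kos^n_j)$, so that $Z_0=\omega_X$. The extensions $0\to Z_{i+1}\to\Kos^n_i\to Z_i\to0$ for $i<j$ compose to a class $\xi_j\in\Ext^j(\omega_X,Z_j)$. We have $\nu(X)\leq j$ if and only if $\xi_{j+1}=0$.

Filter $\Kos^n$ by the total number $p$ of factors from $W$. The graded pieces are the complexes $\Sym^\bullet W\otimes\wedge^{p-\bullet}W\otimes\Omega^{n-p}_{X/k}$, and the filtration splits locally on $X$. Hence $Z_j$ surjects onto $Q_j=\Sym^jW\otimes\Omega^{n-j}_{X/k}$, and the kernel is an iterated extension of sums of copies of $\Omega^{n-p}_{X/k}$ with $p>j$.

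Take the quotient of $\Kos^n_i$ formed by the pieces $p=i,i+1$, and push it out along $\Sym^iW\otimes W\to\Sym^{i+1}W$. The result is an extension of $Q_i$ by $Q_{i+1}$ whose class is contraction with $\pm\kappa$. The induced map $Z_{i+1}\to Q_{i+1}$ is $i+1$ times the projection. So the image of $\xi_j$ in
$$
\Ext^j(\omega_X,Q_j)=\Sym^jW\otimes H^j(X,\wedge^jT_X)
$$
is a nonzero rational multiple of $\kappa^j$. This proves (1). It also proves (2), since $\Ext^{j+1}(\omega_X,\Omega^{n-p}_{X/k})=H^{j+1}(X,\wedge^pT_X)$. For the last assertion of (2), take $j=n-1$.

If $\omega_X$ is ample, (3) follows from (2) and Akizuki--Nakano vanishing. Suppose $\omega_X$ is trivial. The class $\kappa$ involves only a finite dimensional subspace of $W$. We replace $W$ by this subspace and $\Omega_{X/\Q}$ by the corresponding extension $\Omega'$ of $\Omega_{X/k}$. This replaces each $\Kos^m$ by a retract with the same augmentation, so it changes neither $\nu$ nor $\lambda$.

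The ring $S=\Sym(W^\vee)$ acts on $\Sym W$ by differentiation, and $\Sym W$ is an injective $S$-module. Let $\Gamma$ be the \v{C}ech complex of
$$
\Sym W\otimes\wedge^\bullet\Omega'=\bigoplus_m\Kos^m[-m].
$$
It is a bounded complex of injective $S$-modules with $H^i(\Gamma)=\bigoplus_mH^{i-m}(X,\Omega^m_{X/k})$. An element $\delta\in W^\vee$ acts on cohomology by contraction with $\pm\kappa(\delta)$. The Chern class of an ample line bundle lifts to $H^1(X,\Omega')$ by $d\log$, so it defines an $S$-linear map $\Gamma\to\Gamma[2]$. Its $i$th power induces an isomorphism $H^{n-i}(\Gamma)\to H^{n+i}(\Gamma)$ by the hard Lefschetz theorem. By Deligne's criterion \cite[Th\'eor\`eme 1.5]{Del}, $\Gamma$ is then the direct sum of its shifted cohomology modules in $D(S)$.

Let $\mathfrak{m}\subset S$ be the ideal generated by $W^\vee$, and put $j=\lambda(X)$. A generator of $H^0(X,\omega_X)\subset H^n(\Gamma)$ is killed by $\mathfrak{m}^{j+1}$. By the splitting, it lifts to $H^n$ of $R\Hom_S(S/\mathfrak{m}^{j+1},\Gamma)$. The latter is the \v{C}ech complex of $\bigoplus_m\Kos^m_{\leq j}[-m]$. The component $m=n$ of the lift is a section of $\Kos^n_{\leq j}\to\omega_X$, so $\nu(X)\leq j$.
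\end{proof}

\begin{proof}[Proof of Corollary \ref{corollary-examples}]
In (1) and (2) the divisor $-K_X$ is not big, so $\Ddim(X)=\max(n+1,2\nu(X))$.

(1) For a curve, $\kappa(\delta)$ is the tangent vector obtained by applying $\delta$ to the coordinates of its moduli point in an \'etale chart defined over $\overline\Q$. The common kernel of the derivations of $\mathbf{C}$ is $\overline\Q$. So $\kappa=0$ exactly when the curve can be defined over $\overline\Q$. Write $X=X'\times X''$, where $X'$ is the product of the $m$ factors with $\kappa\neq0$. Choose $\delta$ with $\kappa(\delta)\neq0$ on each of them. Then $\kappa(\delta)^m\neq0$ on $X$ by the K\"unneth formula, so $\nu(X)\geq m$. On the other hand, $\Omega_{X''/\Q}\to\Omega_{X''/k}$ splits. The wedge product then gives a map $\Kos^m(X')\boxtimes\omega_{X''}\to\Kos^n_{\leq m}(X)$ over $\omega_X$, whose source is a resolution of $\omega_X$. So $\nu(X)\leq m$.

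(2) Apply Proposition \ref{prop-nu}(3). On an abelian variety, $H^j(X,\wedge^jT_X)=\Hom(\wedge^jH^0(\Omega_{X/k}),\wedge^jH^1(\cO_X))$, and $\kappa(\delta)^j$ is $\pm j!$ times the $j$th exterior power of $\kappa(\delta)$.

(3) Let $d\geq3$, and assume that the coefficients of the equation of $X$ are algebraically independent over $\Q$. Put $\sigma=(n+2)(d-2)$ and $\mathbf{P}=\mathbf{P}^{n+1}$. Let $e\in H^1(X,T_X(-d))$ be the class of the normal bundle sequence. The classes $\kappa(\delta)$ are exactly the products $ge$, where $g$ is a form of degree $d$. The powers $g^j$ span the forms of degree $jd$. The Jacobian ideal kills $e$ and contains all forms of degree greater than $\sigma$. Hence $\lambda(X)\leq\sigma/d$.

Bott's formula gives $H^j(X,\wedge^{j+1}T_{\mathbf{P}}|_X(-(j+1)d))=0$ for $0\leq j<n$. So multiplication by $e$ is injective on $H^j(X,\wedge^jT_X(-jd))$ for these $j$, and $e^n\neq0$. The space $H^n(X,\wedge^nT_X(-nd))$ is Serre dual to $H^0(X,\cO_X(\sigma))$. Thus $he^n\neq0$ for some monomial $h$ of degree $\sigma$. If $j\leq n$ and $jd\leq\sigma$, a factor of $h$ of degree $jd$ does not kill $e^j$. Therefore
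$$
\lambda(X)=\min(n,\lfloor\sigma/d\rfloor).
$$
For $d\geq n+2$ this equals $n$, and $\Ddim(X)=2n$. For $d\leq n+1$ it equals $\lfloor\sigma/d\rfloor$, and $X$ is Fano. A smooth hypersurface satisfies $H^q(X,\Omega^a_{X/k}(t))=0$ whenever $0<q<n$, $a+q\neq n$, and $t\neq0$ \cite[Satz 8.11]{Fle}. Since $\wedge^pT_X=\Omega^{n-p}_{X/k}(n+2-d)$, Proposition \ref{prop-nu} gives $\nu(X)=\lambda(X)$. Now apply Theorem \ref{theorem-main}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corollary-values}]
By Theorem \ref{theorem-main}, a diagonal dimension larger than $n+1$ equals $2\nu(X)$. Projective space gives the value $n$, and Corollary \ref{corollary-examples}(1) gives all the other values listed. If $n\geq2$, then $2n>n+1$, so $\Ddim(X)=2n$ is equivalent to $\nu(X)=n$. By Proposition \ref{prop-nu}(2), this is equivalent to $\lambda(X)=n$.
\end{proof}

\begin{thebibliography}{CHWW13}

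\bibitem[AGH19]{AGH} B.~Antieau, D.~Gepner, and J.~Heller. $K$-theoretic obstructions to bounded t-structures. \emph{Invent. Math.} 216, 2019.

\bibitem[Bar15]{Bar} C.~Barwick. On exact $\infty$-categories and the theorem of the heart. \emph{Compos. Math.} 151, 2015.

\bibitem[BF12]{BF} M.~Ballard and D.~Favero. Hochschild dimensions of tilting objects. \emph{Int. Math. Res. Not.}, 2012.

\bibitem[BL23]{BL} R.~Burklund and I.~Levy. On the $K$-theory of regular coconnective algebras. \emph{Selecta Math.} 29, 2023.

\bibitem[BVdB03]{BVdB} A.~Bondal and M.~Van den Bergh. Generators and representability of functors in commutative and noncommutative geometry. \emph{Mosc. Math. J.} 3, 2003.

\bibitem[CHWW13]{CHWW} G.~Corti\~nas, C.~Haesemeyer, M.~Walker, and C.~Weibel. $K$-theory of cones of smooth varieties. \emph{J. Algebraic Geom.} 22, 2013.

\bibitem[Del68]{Del} P.~Deligne. Th\'eor\`eme de Lefschetz et crit\`eres de d\'eg\'en\'erescence de suites spectrales. \emph{Publ. Math. IH\'ES} 35, 1968.

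\bibitem[Dri04]{Dri} V.~Drinfeld. DG quotients of DG categories. \emph{J. Algebra} 272, 2004.

\bibitem[EL21]{EL} A.~Elagin and V.~Lunts. Three notions of dimension for triangulated categories. \emph{J. Algebra} 569, 2021.

\bibitem[Fle81]{Fle} H.~Flenner. Divisorenklassengruppen quasihomogener Singularit\"aten. \emph{J. Reine Angew. Math.} 328, 1981.

\bibitem[Goo85]{Goo1} T.~Goodwillie. Cyclic homology, derivations, and the free loopspace. \emph{Topology} 24, 1985.

\bibitem[Goo86]{Goo2} T.~Goodwillie. Relative algebraic $K$-theory and cyclic homology. \emph{Ann. of Math.} 124, 1986.

\bibitem[HHL23]{HHL} A.~Hanlon, J.~Hicks, and O.~Lazarev. Resolutions of toric subvarieties by line bundles and applications. arXiv:2303.03763.

\bibitem[Kel98]{Kel} B.~Keller. On the cyclic homology of ringed spaces and schemes. \emph{Doc. Math.} 3, 1998.

\bibitem[KK24]{KK} D.~Kirstein and C.~Kremer. A twisted Bass--Heller--Swan decomposition for localising invariants. arXiv:2410.22877.

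\bibitem[LT19]{LT1} M.~Land and G.~Tamme. On the $K$-theory of pullbacks. \emph{Ann. of Math.} 190, 2019.

\bibitem[LT23]{LT2} M.~Land and G.~Tamme. On the $K$-theory of pushouts. arXiv:2304.12812.

\bibitem[Nee21]{Nee} A.~Neeman. A counterexample to vanishing conjectures for negative $K$-theory. \emph{Invent. Math.} 225, 2021.

\bibitem[Ola21]{Ola} N.~Olander. The diagonal dimension of curves. arXiv:2106.15657.

\bibitem[Pro76]{Pro} C.~Procesi. The invariant theory of $n\times n$ matrices. \emph{Adv. Math.} 19, 1976.

\bibitem[Rou08]{Rou} R.~Rouquier. Dimensions of triangulated categories. \emph{J. K-Theory} 1, 2008.

\bibitem[RSW24]{RSW} M.~Ramzi, V.~Sosnilo, and C.~Winges. Every spectrum is the $K$-theory of a stable $\infty$-category. arXiv:2401.06510.

\bibitem[TT90]{TT} R.~Thomason and T.~Trobaugh. Higher algebraic $K$-theory of schemes and of derived categories. In \emph{The Grothendieck Festschrift, Vol. III}. Birkh\"auser, 1990.

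\bibitem[VZ05]{VZ} E.~Viehweg and K.~Zuo. Complex multiplication, Griffiths--Yukawa couplings, and rigidity for families of hypersurfaces. \emph{J. Algebraic Geom.} 14, 2005.

\end{thebibliography}

\end{document}
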